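# The Ehrenfeucht–Mycielski sequence is normal

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ehrenfeucht–Mycielski sequence is the binary sequence that always contradicts the prediction made from its longest repeated suffix. The balance conjecture, dating from 1992, states that its ones have limiting frequency $1/2$. We prove this conjecture, and more strongly that the sequence is normal. We also show that the longest repeated word among the first $n$ letters has length $(1+o(1))\log_2 n$, and that every word of length $\ell$ appears among the first $2^{(2+o(1))\ell}$ letters. The results hold for every seed.

## 1. Introduction

The Ehrenfeucht–Mycielski (EM) sequence [3] is
$$0100110101110001000011110110010100100111\ldots$$
It starts with the seed $010$. Given $x_1\cdots x_n$, find its longest suffix that has occurred earlier, and take the latest earlier occurrence. Then $x_{n+1}$ is the complement of the letter that followed that occurrence.

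Let $L_n$ be the length of this suffix, called the *match length*, and put
$$T_K=\min\{n: L_n\ge K\}.$$
The *cover time* $C_\ell$ is the least $n$ such that $x_1\cdots x_n$ contains every word of length $\ell$. All logarithms are to base 2.

### Previous results

Ehrenfeucht and Mycielski proved that every word occurs in the sequence. The *balance conjecture* [3, 5] states that the frequency of ones tends to $1/2$. Experiments suggest more, namely that the sequence is *normal*: every word of length $\ell$ has limiting frequency $2^{-\ell}$. To my knowledge, the best previous results are the following.

- **Frequencies.** After work of McConnell [9], Sutner [12] confined the limit points of the frequency of ones to $[0.11,0.89]$. Kieffer and Szpankowski [5] improved this to $[1/4,3/4]$. Building on their method, Krishna and Nandakumar [6] gave the interval $[1/25,8/11]$ for words of length two.
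- **Match lengths.** Trivially $T_K\le 2^K+K$. The known lower bound is $T_K=\Omega(2^{K/2})$; see [6, §2.3], where it is credited to [12].
- **Cover times.** Herman and Soltys [4] bounded $C_\ell$ by an Ackermann function. McConnell [10] gave a tower of exponentials of height about $\ell$.

### New results

Call an infinite binary sequence *contrary* if, for some integer $s\ge1$:

> **(P)** Whenever a word of length at least $s$ occurs twice, its first two occurrences are followed by different letters.

The EM rule with any seed of length $s$ gives such a sequence. Indeed, suppose that $|w|\ge s$ and that the first two occurrences of $w$ end at $m<n$. The longest repeated suffix of $x_1\cdots x_n$ ends with $w$, so its only earlier occurrence ends at $m$. Hence $x_{n+1}\ne x_{m+1}$.

The quantities $L_n$, $T_K$ and $C_\ell$ are defined in the same way for every contrary sequence.

**Theorem 1.** *Every contrary sequence is normal. In particular, the balance conjecture is true. More generally, let $I_n\subseteq[1,n]$ be intervals with $|I_n|=n^{1-o(1)}$. Then the frequency of each word $w$ in $(x_i)_{i\in I_n}$ tends to $2^{-|w|}$.*

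**Theorem 2.** *For every contrary sequence, $T_K=2^{K+o(K)}$. Equivalently,*
$$\max_{m\le n}L_m=(1+o(1))\log n.$$

**Theorem 3.** *For every contrary sequence the following hold.*

*(a) $C_\ell\le 2^{(2+o(1))\ell}$.*

*(b) For every $\varepsilon>0$ and all large $\ell$, the proportion of words of length $\ell$ missing from the first $2^{(1+\varepsilon)\ell}$ letters is at most $\exp(-\varepsilon^2\ell/18)$.*

### Method and credits

We share the block-entropy viewpoint of Case and Lutz [2], which builds on [1]. They measure the information in individual sequences by the entropy and mutual information of empirical block distributions. They then obtain normality by showing that vanishing mutual information forces maximal block entropy. We study the entropy of the *repeated* blocks of a prefix, and show that a letter of a random repeated block shares almost no information with the letters before it.

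The new ingredient is an algebraic structure on the repeated words. Outside a negligible set, they can be encoded by polynomials over $\mathbb F_2$ so that adding suitable shifted rows of Pascal's triangle produces shorter repeated words. This gives $h!$ ways to shorten a repeated word by $2h$ letters. If the letters were partly predictable, the number of repeated words would grow faster than any fixed exponential as the length decreases. This is impossible at a suitably chosen length.

Several ideas come from earlier work. The closed walks of Section 2 are a form of McConnell's excursions [9] and Sutner's de Bruijn cycles [12]. Good and bad words, and the rarity of bad words, appear in [5]. The entropy step was suggested by entropy growth under convolution [8] and by the randomizing effect of Pascal's triangle modulo 2 [7, 11]. The proofs below use none of these results. They rely only on elementary properties of Shannon entropy and on the Azuma–Hoeffding inequality.

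## 2. Repeated words form circuits

Fix a sequence $x$ satisfying (P). For $n\ge j$, write $W_j(n)=x_{n-j+1}\cdots x_n$, and say that this word occurs *at* $n$. Occurrences may overlap.

**Lemma 4.** *Every word occurs infinitely often.*

*Proof.* This holds for the empty word. Suppose that it holds for $w$. For every $j\ge s$, some word $uw$ with $|u|=j$ occurs twice. By (P), both $uw0$ and $uw1$ occur. Since $j$ is arbitrary, $w0$ and $w1$ occur infinitely often. ∎

Let $t_1(w)<t_2(w)$ be the first two positions at which $w$ occurs. Define the disjoint finite sets
$$A_j=\{t_1(w):|w|=j\},\qquad B_j=\{t_2(w):|w|=j\}.$$
For $|w|\ge s$, property (P) says that $\{t_1(w0),t_1(w1)\}=\{t_1(w)+1,t_2(w)+1\}$. Therefore
$$n\in A_j\cup B_j\iff n+1\in A_{j+1}\qquad(j\ge s).\tag{1}$$

A word of length at least $s$ is *good* if it is not a prefix of $x$ and its first two occurrences are preceded by different letters. Otherwise it is *bad*.

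View a word of length $j$ as an edge of the de Bruijn graph, directed from its prefix of length $j-1$ to its suffix of length $j-1$. Each vertex has two incoming and two outgoing edges. A *circuit* is a closed walk without repeated edges. A *run* of a set of integers is a maximal interval contained in it.

**Lemma 5.** *Let $j>s$.*

*(a) For each run $I$ of $A_j$, the words $W_j(n)$, $n\in I$, form a circuit.*

*(b) For each run $J$ of $A_j\cup B_j$, the words $W_j(n)$, $n\in J\cap B_j$, form a possibly empty circuit. It contains at most one bad word other than $x_1\cdots x_j$.*

*Proof.* (a) We use induction over the runs, from left to right. Let $I=[p,q]$. Its words are distinct and form a walk ending at the vertex $v=W_{j-1}(q)$. Since $q+1\notin A_j$, (1) gives $q\notin A_{j-1}\cup B_{j-1}$. Thus $t_2(v)<q$, and both $v0$ and $v1$ have occurred by time $q$.

The edges that have occurred by time $q$ are partitioned into the earlier circuits and the present walk. If the present walk were not closed, the in-degree of $v$ in this edge set would exceed its out-degree. That is impossible, because the out-degree is 2.

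(b) Let $J=[p,q]$. By (1), $[p+1,q+1]$ is a run of $A_{j+1}$, so (a) gives $W_j(p)=W_j(q+1)$. Deleting last letters gives $W_{j-1}(p-1)=W_{j-1}(q)$. Hence the walk $W_j(p),\dots,W_j(q)$ is closed. Each run of $A_j$ that meets $J$ lies in $J$, and by (a) it gives a closed subwalk. Cutting out these subwalks leaves a closed walk whose edges are the distinct words $W_j(n)$, $n\in J\cap B_j$.

Let $w$ be a bad word on this circuit that is not a prefix of $x$. Its first two occurrences are preceded by the same letter, so $t_2(w)\notin A_{j+1}$. By (1), $t_2(w)-1\notin A_j\cup B_j$. Thus $t_2(w)=p$, which determines $w$. ∎

From now on $K>s+1$, and
$$N=T_K-1,\qquad R=\{w:t_2(w)\le N\},\qquad R_j=R\cap\{0,1\}^j.$$
The set $R$ is closed under taking factors (contiguous subwords), and $|R_j|\le N$. All words in $R$ have length less than $K$. So $x_1\cdots x_N$ has exactly $N-K+1$ distinct factors of length $K$, which gives $T_K\le 2^K+K$.

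Since $L_{N+1}\ge K$, we have, using (1),
$$N+1\notin A_j\quad(j\le K),\qquad N\notin A_j\cup B_j\quad(s\le j<K).\tag{2}$$
In particular,
$$t_2(w)<N\quad\text{for all }w\in R\text{ with }|w|\ge s.\tag{3}$$

**Lemma 6.** *Let $s<j<K$.*

*(a) $R_j$ is an edge-disjoint union of circuits, and it contains $x_1\cdots x_j$.*

*(b) For every integer $p\ge1$, there are at most $2^{p+1}+|R_j|/p$ bad words in $R_j$.*

*(c) $|R_{K-1}|\to\infty$ as $K\to\infty$.*

*Proof.* (a) By (2), every run of $A_j\cup B_j$ lies entirely below or entirely above $N$. So $R_j$ is a union of circuits from Lemma 5(b). The first run of $A_{j+1}$ has the form $[j+1,q]$, and $q\le N$ by (2). Lemma 5(a) gives $W_j(j)=W_j(q)$, so $x_1\cdots x_j\in R_j$.

(b) Every word on a circuit with $i$ edges has period $i$ (a vacuous condition if $i\ge j$). At most $2^i$ words of length $j$ have period $i$. Hence at most $2^{p+1}-2$ of our nonempty circuits have $p$ or fewer edges. At most $|R_j|/p$ have more. Now apply the last assertion of Lemma 5(b).

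(c) By (a), the prefix $x_1\cdots x_{K-1}$ has a period that is at most $|R_{K-1}|$. For each $m$, this prefix contains $0^m1$ once $K$ is large, and then all its periods exceed $m$. ∎

## 3. Polynomial coordinates

For a word $w$ with $|w|\ge s$ and letters $a,b$, define two *labels* in $\mathbb F_2$:

- $\lambda(aw)=0$ if the first occurrence of $w$ is preceded by $a$, and $\lambda(aw)=1$ otherwise.
- $\rho(wb)=0$ if the first occurrence of $w$ is followed by $b$, and $\rho(wb)=1$ otherwise.

We always have $\rho(w0)\ne\rho(w1)$. If $w$ is good, then also $\lambda(0w)\ne\lambda(1w)$.

**Lemma 7.** *Let $w$ be good, and let $a,b$ be letters.*

*(a) $\lambda(awb)=\rho(awb)=\lambda(aw)+\rho(wb)$.*

*(b) Suppose that $\lambda(aw)+\rho(wb)=1$. If $aw\in R$, then $wb\in R$. If $wb\in R$ and $wb$ is good, then $aw\in R$.*

*Proof.* (a) With their neighbouring letters, the first two occurrences of $w$ read $\alpha w\beta$ and $\bar\alpha w\bar\beta$, where a bar denotes the complement. Thus $\lambda(aw)=a+\alpha$ and $\rho(wb)=b+\beta$.

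These two occurrences contain the first occurrences of $0w$, $1w$, $w0$ and $w1$. So the first occurrence of $aw$ is followed by $a+\alpha+\beta$, and the first occurrence of $wb$ is preceded by $b+\alpha+\beta$. Both labels of $awb$ therefore equal $a+b+\alpha+\beta$.

(b) By (a), both labels of $awb$ are 1. From $\rho(awb)=1$ and (P) we get
$$t_1(awb)=t_2(aw)+1.$$
If $aw\in R$, then $t_1(awb)\le N$ by (3). Since $\lambda(awb)=1$, the occurrence of $wb$ at $t_1(awb)$ is not its first. Hence $wb\in R$.

If $wb\in R$ is good, then $\lambda(awb)=1$ shows that its second occurrence is preceded by $a$. Hence $t_2(aw)<t_1(awb)\le N$. ∎

We work in the polynomial ring $\mathbb F_2[S]$, with $\deg 0=-\infty$. For $0\le q\le d$, put
$$E_{d,q}=S^q(1+S)^{d-q}.$$
This polynomial has degree $d$.

Fix integers $c>s$ and $D\ge1$. For a word $v$ of length $c$ and a word $z=z_1\cdots z_d$, define
$$\Psi_v(z)=S^d+\sum_{q=0}^{d-1}\rho(vz_1\cdots z_{q+1})\,S^q .$$
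Given $v$, the letters $z_1,\dots,z_q$ and the coefficients of $S^0,\dots,S^{q-1}$ determine each other, for every $q\le d$. Put
$$\mathcal P_d(v)=\{\Psi_v(z):|z|=d,\ vz\in R\}.$$
Call $v$ *clean* if every word of $R$ that contains $v$ and has length at most $c+D$ is good.

**Lemma 8 (descent).** *Let $v$ be clean, let $1\le d\le D$ and $0\le q\le d$, and let $P\in\mathcal P_d(v)$. If $P+E_{d,q}$ has degree exactly $d-1$, then $P+E_{d,q}\in\mathcal P_{d-1}(v)$.*

*Proof.* A *frame* is a pair of words $(y,z)$ with $yvz\in R$ and $|y|+|z|\le D$. Its *word* is $yvz$, which is good because $v$ is clean. Its *weight* is
$$E(y,z)=(1+S)^{|y|}S^{|z|}.$$

*Step 1: a sum that does not depend on the path.* Build a frame from the pair of empty words by adding one letter at a time, on the left of $y$ or on the right of $z$. All intermediate pairs are frames. Consider a step from a frame with word $w$ and weight $E$. A left step to $aw$ contributes $\lambda(aw)E$, and a right step to $wb$ contributes $\rho(wb)E$. Let $\Phi(y,z)$ be the sum of the contributions.

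This sum does not depend on the order of the steps. It suffices to check an interchange of adjacent left and right steps. The two ways to pass from $w$ to $awb$ contribute
$$\lambda(aw)E+\rho(awb)(1+S)E\qquad\text{and}\qquad \rho(wb)E+\lambda(awb)SE.$$
These are equal by Lemma 7(a).

Note that $\deg\Phi(y,z)<|y|+|z|$. Put $\Psi(y,z)=\Phi(y,z)+E(y,z)$. When $y$ is empty, $\Psi(y,z)=\Psi_v(z)$.

*Step 2: sliding.* Suppose that $(ay,z)$ is a frame, and put $w=yvz$. Choose $b$ with $\lambda(aw)+\rho(wb)=1$. By Lemma 7(b), $(y,zb)$ is a frame. Conversely, if $(y,zb)$ is a frame, choose $a$ satisfying the same equation. Lemma 7(b) then shows that $(ay,z)$ is a frame. In either case,
$$\Psi(ay,z)+\Psi(y,zb)=\bigl(\lambda(aw)+(1+S)+\rho(wb)+S\bigr)E(y,z)=0.$$
So the set of values of $\Psi$ on frames with given lengths $|y|$ and $|z|$ depends only on $|y|+|z|$. Taking $y$ empty shows that this set is $\mathcal P_{|y|+|z|}(v)$.

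*Step 3: removing a letter.* By Step 2, there is a frame with $|y|=d-q$, $|z|=q$ and $\Psi(y,z)=P$. Then $\Phi(y,z)=P+E_{d,q}$. This frame arises in one step from a frame $(y',z')$ with $|y'|+|z'|=d-1$. Hence
$$\Phi(y,z)=\Phi(y',z')+\gamma E(y',z')\quad\text{for some }\gamma\in\mathbb F_2.$$
The left side has degree $d-1$, whereas $\deg\Phi(y',z')<d-1$. So $\gamma=1$, and $P+E_{d,q}=\Psi(y',z')\in\mathcal P_{d-1}(v)$. ∎

## 4. Many ways to descend

Fix an integer $r\ge1$, and put
$$h=2^r,\qquad D=2h^2,\qquad Q=\{2h\sigma+2^\kappa:\ 0\le\sigma<h,\ 1\le\kappa\le r\}.$$
Then $Q\subseteq[0,D-1]$ and $|Q|=hr$. For a permutation $\pi$ of $\{0,\dots,h-1\}$ and a vector $e=(e_0,\dots,e_{h-1})\in\{0,1,2,3\}^h$, define
$$F_\pi=\sum_{i=0}^{h-1}E_{D-2i-1,\;2h\pi(i)},\qquad G_e=\sum_{i=0}^{h-1}E_{D-2i,\;e_i}.$$
All terms are defined, since $2h\pi(i)\le D-2h<D-2i-1$ and $e_i\le3<D-2i$.

**Lemma 9.**

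*(a) If $\pi\ne\pi'$, then $F_\pi\ne F_{\pi'}$, and the lowest exponent at which their coefficients differ belongs to $Q$.*

*(b) If $v$ is clean and $P\in\mathcal P_D(v)$, there is a vector $e$ such that*
$$P+G_e+F_\pi\in\mathcal P_{D-2h}(v)\quad\text{for every }\pi.$$

*Proof.* (a) Let $\sigma$ be least such that $i=\pi^{-1}(\sigma)$ differs from $i'=(\pi')^{-1}(\sigma)$. In $F_\pi+F_{\pi'}$, the terms belonging to values smaller than $\sigma$ cancel. The terms belonging to larger values are divisible by $S^{2h(\sigma+1)}$. The two remaining terms add up to
$$S^{2h\sigma}(1+S)^m\bigl(1+(1+S)^{2|i-i'|}\bigr)$$
for some $m\ge0$.

Write $2|i-i'|=2^\kappa g$ with $g$ odd. Since $0<|i-i'|<2^r$, we have $1\le\kappa\le r$. Moreover,
$$(1+S)^{2^\kappa g}=(1+S^{2^\kappa})^g=1+S^{2^\kappa}+\text{higher terms}.$$
As $2^\kappa<2h$, the lowest term of $F_\pi+F_{\pi'}$ is $S^{2h\sigma+2^\kappa}$.

(b) The coefficient of $S^{d-j}$ in $E_{d,q}$ is $\binom{d-q}{j}$ modulo 2. This has two consequences.

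1. As $q$ runs through $0,1,2,3$, the pair of coefficients of $S^{d-1}$ and $S^{d-2}$ takes all four values.
2. For $j<2h$, the parity of $\binom mj$ depends only on $m$ modulo $2h$, because $(1+S)^{2h}=1+S^{2h}$. Hence $\deg(E_{d,2h\sigma}+E_{d,0})\le d-2h$.

Put $P_0=P$. Given $P_i$ of degree $d=D-2i$, with $i<h$, use the first fact to choose $e_i$ so that
$$P_{i+1}=P_i+E_{d,e_i}+E_{d-1,0}$$
has degree exactly $d-2$. Then $P_i+E_{d,e_i}=P_{i+1}+E_{d-1,0}$ has degree exactly $d-1$. Thus, when we add the $2h$ polynomials
$$E_{D,e_0},\ E_{D-1,0},\ E_{D-2,e_1},\ E_{D-3,0},\ \dots$$
to $P$ in this order, each addition lowers the degree by exactly one. The final degree is $D-2h$.

Now replace each $E_{D-2i-1,0}$ by $E_{D-2i-1,\,2h\pi(i)}$. By the second fact, this changes the partial sums only in degrees at most $D-2h-1$. So each addition still lowers the degree by exactly one. Applying Lemma 8 at each of the $2h$ steps proves the claim. ∎

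## 5. The entropy inequality and the proof of Theorem 2

We write $H$ for Shannon entropy and keep the parameters $r,h,D$ of Section 4.

**Proposition 10.** *Let $c>s$ and $k=c+D<K$. Let $U$ be the number of words of length $c$ that are not clean. Let $X=X_1\cdots X_k$ be uniformly distributed on $R_k$, and put*
$$\eta=H(X_{c+1}\mid X_1,\dots,X_c).$$
*Then $c\eta\le\log|R_k|$, and*
$$\log h!\ \le\ \log\frac{|R_{k-2h}|+2^DU}{|R_k|}+2h+hr\eta.\tag{4}$$

*Proof.* By Lemma 6(a), $R_k$ is a nonempty edge-disjoint union of circuits. So $X_1\cdots X_{k-1}$ and $X_2\cdots X_k$ have the same distribution. Put $\eta_j=H(X_{j+1}\mid X_1,\dots,X_j)$. For $1\le j<k$,
$$\eta_j\le H(X_{j+1}\mid X_2,\dots,X_j)=\eta_{j-1}.$$
It follows that $c\eta\le\eta_0+\dots+\eta_{c-1}\le H(X)=\log|R_k|$. It also follows that $\eta_j\le\eta$ for $c\le j<k$.

Put $V=X_1\cdots X_c$ and
$$P=\Psi_V(X_{c+1}\cdots X_k)=S^D+\sum_{q<D}\xi_qS^q .$$
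Define $e$ as a function of $X$: if $V$ is clean, take a vector supplied by Lemma 9(b), and otherwise take the zero vector. Let $\pi$ be a uniformly random permutation, independent of $X$, and put
$$Y=(V,\ P+G_e+F_\pi).$$
The triple $(X,Y,e)$ determines $F_\pi$, and hence $\pi$ by Lemma 9(a). Therefore
$$\log|R_k|+\log h!=H(X,\pi)\le H(Y)+H(e)+H(X\mid Y,e).\tag{5}$$
We bound the three terms on the right.

If $V$ is clean, the second component of $Y$ lies in $\mathcal P_{D-2h}(V)$. There are at most $|R_{k-2h}|$ such values of $Y$. For each other $V$, the second component has degree less than $D$, so it has at most $2^D$ possible values. Thus
$$H(Y)\le\log\bigl(|R_{k-2h}|+2^DU\bigr).$$

Since $e$ has at most $4^h$ values, $H(e)\le2h$.

Finally, $V$ is part of $Y$, and $X$ is equivalent to $(V,\xi_0,\dots,\xi_{D-1})$. The chain rule gives
$$H(X\mid Y,e)=\sum_{q=0}^{D-1}H(\xi_q\mid Y,e,\xi_0,\dots,\xi_{q-1}).$$
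In the $q$th term, the conditioning variables determine all coefficients of $F_\pi$ in degrees below $q$. If $q\notin Q$, then by Lemma 9(a) these determine the coefficient of $S^q$ in $F_\pi$. Together with $Y$ and $e$, that coefficient determines $\xi_q$, so the term is zero. If $q\in Q$, the term is at most
$$H(\xi_q\mid V,\xi_0,\dots,\xi_{q-1})=\eta_{c+q}\le\eta.$$
Hence $H(X\mid Y,e)\le hr\eta$. Substituting the three bounds into (5) gives (4). ∎

**Proof of Theorem 2.** Fix integers $M\ge1$ and $r>2M+5$, and let $K\to\infty$. For each $K$, choose $k\in\{1,\dots,K-1\}$ maximizing $2^{Mk}|R_k|$. Then
$$|R_j|\le2^{M(k-j)}|R_k|\qquad(1\le j<K).\tag{6}$$
Taking $j=K-1$ gives
$$2^{M(K-1-k)}|R_{K-1}|\le|R_k|\le N.$$
By Lemma 6(c), it follows that $|R_k|\to\infty$, hence that $k\to\infty$, and that
$$K-1-k\le\frac{\log N}{M}.\tag{7}$$

Put $c=k-D$, so that $c>s$ for large $K$. A word of length $c$ that is not clean is a factor of a bad word in some $R_j$ with $c\le j\le k$. Each such bad word has at most $D+1$ factors of length $c$. By Lemma 6(b) and (6), for every $p\ge1$,
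$$\frac{U}{|R_k|}\le(D+1)^2\left(\frac{2^{p+1}}{|R_k|}+\frac{2^{MD}}p\right).$$
Here $D$ and $M$ are fixed, $|R_k|\to\infty$, and $p$ is arbitrary. So $U/|R_k|\to0$. For large $K$ we therefore have $2^DU\le|R_k|$, and (6) gives
$$|R_{k-2h}|+2^DU\le2^{2hM+1}|R_k|.$$

Since $h!\ge(h/4)^h$, we have $\log h!\ge h(r-2)$. Inequality (4) now yields
$$h(r-2)\le2hM+1+2h+hr\eta,$$
and hence
$$\eta\ge1-\frac{2M+5}{r}.$$
In particular, the mutual information between $X_{c+1}$ and $X_1\cdots X_c$ is at most $(2M+5)/r$.

Proposition 10 also gives $c\eta\le\log N$. Combining this with (7), we obtain, for all large $K$,
$$K\le D+1+\left(\frac{1}{1-(2M+5)/r}+\frac1M\right)\log N.$$
Divide by $\log N$ and let $K\to\infty$, then $r\to\infty$, and then $M\to\infty$. This gives $\limsup_{K\to\infty} K/\log T_K\le1$. Together with $T_K\le2^K+K$, it proves that $T_K=2^{K+o(K)}$.

The equivalent form follows because $\max_{m\le n}L_m=K$ exactly when $T_K\le n<T_{K+1}$. ∎

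## 6. Normality

**Proof of Theorem 1.** Fix $\ell\ge1$. Let $\nu_n$ be the empirical distribution of the overlapping blocks of length $\ell$ in $(x_i)_{i\in I_n}$. Put $k=1+\max_{m\le n}L_m$. By Theorem 2, $k=(1+o(1))\log n$.

Let $Z$ be the block of length $k$ at a uniformly random position inside $I_n$. All blocks of length $k$ in $x_1\cdots x_n$ are distinct, so
$$H(Z)=\log(|I_n|-k+1)=(1-o(1))k.$$

Cut $Z$ into $\lfloor k/\ell\rfloor$ blocks of length $\ell$ and a remainder of fewer than $\ell$ letters. The distribution of each of these blocks is within total variation distance $O(k/|I_n|)=o(1)$ of $\nu_n$. Entropy is subadditive, and it is uniformly continuous on distributions over the fixed set $\{0,1\}^\ell$. Hence
$$(1-o(1))k\le\frac k\ell\bigl(H(\nu_n)+o(1)\bigr)+\ell.$$
So $H(\nu_n)\to\ell$. The uniform distribution is the only distribution on $\{0,1\}^\ell$ with entropy $\ell$. By compactness, $\nu_n$ converges to it. The choice $I_n=[1,n]$ gives normality. ∎

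## 7. Cover times

Again let $N=T_K-1$. By Theorem 2, the number of distinct factors of length $K$ in $x_1\cdots x_N$ is
$$N-K+1=2^{K-o(K)}.\tag{8}$$

**Proof of Theorem 3(a).** For $|y|\ge s$, let $f_m(y)$ be the number of words $u$ of length $m$ such that $uy$ occurs in $x_1\cdots x_N$. If both $0uy$ and $1uy$ occur there, then $uy\in R$. By (3) and (P), both $uy0$ and $uy1$ then occur there too. So for either letter $b$,
$$f_{m+1}(y)\le f_m(y)+f_m(yb).\tag{9}$$

We claim that if $|w|=\ell$ and $yw$ does not occur in $x_1\cdots x_N$, then
$$f_m(y)\le\sum_{j<\ell}\binom mj.$$
The argument is the induction familiar from the Sauer–Shelah lemma. For $\ell=0$ both sides are zero. For $\ell\ge1$ and $m=0$, the claim is $f_0(y)\le1$. The step from $m$ to $m+1$ follows from Pascal's identity and (9), with $b$ the first letter of $w$.

Fix $\varepsilon>0$ and take $K=\lceil(2+\varepsilon)\ell\rceil$. Suppose that some word of length $\ell$ is missing from $x_1\cdots x_N$. Summing the claim over all $y$ of length $s$ gives
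$$N-K+1=\sum_{|y|=s}f_{K-s}(y)\le2^s\sum_{j<\ell}\binom Kj\le2^{s+(1-\delta)K},$$
where $\delta=\delta(\varepsilon)>0$ comes from Hoeffding's bound on the binomial tail. For large $\ell$ this contradicts (8). Hence $C_\ell\le N<2^K+K$. Since $\varepsilon$ is arbitrary, (a) follows. ∎

**Proof of Theorem 3(b).** Take $K=\lceil(1+\varepsilon/2)\ell\rceil$, so that $N\le2^{(1+\varepsilon)\ell}$ for large $\ell$. Let $\mathcal F$ be the set of factors of $x_1\cdots x_N$ of length at most $K$. For large $K$, every word $w$ satisfies
$$\#\{a:aw\in\mathcal F\}=\#\{b:wb\in\mathcal F\}.\tag{10}$$
To see this, put $j=|w|+1$. If $s<j\le K$, the words of length $j$ in $\mathcal F$ form an edge-disjoint union of circuits, by (2) and Lemma 5(a). If $j\le s$, both sides of (10) equal 2 for large $K$, by Lemma 4. If $j>K$, both sides are zero.

Define
$$\mu(w)=\sum_{u:\ uw\in\mathcal F}2^{-|u|}.$$
Then $\mu(wb)\le\mu(w)$, and $\mu(w)=0$ for $w\notin\mathcal F$. For $w\in\mathcal F$, (10) gives
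$$\mu(w0)+\mu(w1)=\sum_u2^{-|u|}\,\#\{a:auw\in\mathcal F\}=2(\mu(w)-1).$$
So the two numbers $\mu(wb)-\mu(w)+1$, for $b=0,1$, have sum zero and lie in $[-1,1]$.

Let $\omega_1,\omega_2,\dots$ be independent fair bits, and let $\tau$ be the least $t$ with $\omega_1\cdots\omega_t\notin\mathcal F$. By the previous paragraph,
$$Z_t=\mu(\omega_1\cdots\omega_t)+\min(t,\tau)$$
is a martingale with increments in $[-1,1]$, and $Z_0$ is a constant. By the Azuma–Hoeffding inequality, for $\theta\ge0$ each of the events $Z_t\ge Z_0+\theta$ and $Z_t\le Z_0-\theta$ has probability at most $\exp(-\theta^2/(2t))$.

By (8), the event $\tau>K$ has probability $2^{-o(K)}$, and on this event $Z_K\ge K$. Hence $Z_0\ge K-o(K)$. In particular, $Z_0-\ell\ge\varepsilon\ell/3$ for large $\ell$.

On the event $\tau\le\ell$ we have $Z_\ell=\tau\le\ell$. Therefore
$$\Pr(\tau\le\ell)\le\exp(-\varepsilon^2\ell/18).$$
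This probability is exactly the proportion of words of length $\ell$ missing from $x_1\cdots x_N$. ∎

## 8. Remaining questions

The proof gives no useful rate of convergence in Theorem 1. It also leaves open whether the constant 2 in Theorem 3(a) can be lowered to the optimal value 1. Theorem 3(b) reaches that value for all but an exponentially small proportion of words.
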